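# Endoscopic character identities for all supercuspidal L-parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a $p$-adic field of large residue characteristic. We prove that Kaletha's supercuspidal $L$-packets satisfy the endoscopic character identities for every element of the centralizer of the parameter, on every rigid inner twist. These identities single out a canonical parametrization of each packet. They were previously known only for a normal abelian subgroup of the centralizer.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension with ramification index $e_F$ and absolute Galois group $\Gamma$. Let $G^*$ be a quasi-split connected reductive $F$-group with Whittaker datum $\mathfrak w$, and let $(G,z)$ be a rigid inner twist of $G^*$ [K16]. A *supercuspidal parameter* is a discrete parameter $\varphi:W_F\to{}^LG$.

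For large $p$, Kaletha [K] attached to $\varphi$ a packet $\Pi_\varphi(G)$. It is the set of constituents of
$$\Pi=\bigoplus_j\pi_j .$$
Here $\varphi$ determines an elliptic torus $S$, the index $j$ runs over the rational classes of admissible embeddings $S\to G$, and $\pi_j$ is a possibly reducible supercuspidal representation.

The centralizer $S_\varphi$ contains $\hat S^\Gamma$ as a normal subgroup and is often non-abelian. Let $S_\varphi^+$ be its cover from [K16]. Each $s\in S_\varphi^+$ determines a refined endoscopic datum with group $H$, a supercuspidal parameter $\varphi^H$, and its stable character $S\Theta_{\varphi^H}$. As usual, $H$ is replaced by a $z$-extension if necessary.

**Theorem A.** *There is a constant $c$, depending only on the absolute rank of $G$, with the following property. Let $p>c\,e_F$, and let $\varphi$ be any supercuspidal parameter. Then there is a unique bijection*
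$$\Pi_\varphi(G)\to \operatorname{Irr}(\pi_0(S_\varphi^+),z),\qquad \pi\mapsto\rho_\pi,$$
*such that for **every** $s\in S_\varphi^+$*
$$S\Theta_{\varphi^H}(f^H)=e(G)\sum_{\pi\in\Pi_\varphi(G)}\operatorname{tr}\rho_\pi(s)\,\Theta_\pi(f).$$
*Here $e(G)$ is the Kottwitz sign, and $f,f^H$ are any functions that match for the transfer factor normalized by $(\mathfrak w,z)$. If $(G,z)=(G^*,1)$, then $\pi$ is $\mathfrak w$-generic if and only if $\rho_\pi$ is trivial.*

This is the refined local Langlands conjecture for supercuspidal parameters when $p$ is large. We do not optimize $c$, and we do not compare the bijection with the Fargues–Scholze spectral action.

### Previous results

Kaletha [K] constructed a bijection between the two sets. It depends on auxiliary choices, including a normalization of geometric intertwining operators. He left open both its canonical form and the identities for $s$ outside $\hat S^\Gamma$.

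The best general result is due to Fintzen, Kaletha and Spice [FKS]. For large $p$ they prove the identities for $s$ lying over $\hat S^\Gamma$, which covers all regular parameters. This extends [KV06, DR, K11, K19]. Recent papers still record the identities as only partly proved [CF, FK] and the bijection as dependent on choices [AO].

Other results concern particular groups or other packets:

- The group $SL_2$ is treated in [LL].
- For classical groups, the identities hold for the packets of Arthur [A13], which are not known in general to be Kaletha's [CF].
- Fu [Fu] and Kazhdan–Varshavsky [KV25] prove stability and an endoscopic decomposition for Fargues–Scholze packets.

### Method

We first compute the transfer of $S\Theta_{\varphi^H}$ by rescaling to a regular parameter (§2). The answer involves a torus $T_s$, which is in general more ramified than $S$. We then recognize it as the trace of an operator $I_s$ on $\Pi$ (§§4–5). The main point is that $s\mapsto I_s$ respects multiplication. We reduce this to groups of type $A$ and prove it there (§6).

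Induction from Levi subgroups of type $A$ is modelled on the finite group theory of [DLM, Bo]. The use of Fourier transforms follows [KV06, DR]. The descent in Yu's construction is a variant of [Sp].

## 2. An explicit formula for the transfer

### 2.1 Conventions

Let $\mathbb F_q$ be the residue field, $\varpi$ a uniformizer, $\breve F$ the completed maximal unramified extension, and $\sigma$ the arithmetic Frobenius. Let $I_F\supset P_F$ be the inertia and wild inertia groups, and let $\tau$ generate tame inertia. Fix an additive character $\psi$ of conductor $\mathfrak p$.

All groups below have rank bounded in terms of the rank of $G$. We may therefore assume that all tori are tame, that the exponential map and Kirillov's orbit method are available, and that the results quoted for large $p$ and $q$ apply. Measures on Lie algebras are self-dual, and measures on groups correspond to them under $\exp$. Sans serif letters denote reductions at a point of the building.

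Let $\Lambda$ be the group generated by the values at $\varpi$ of the rational central cocharacters. Volumes are taken modulo $\Lambda$. An element is *topologically semisimple* if some prime-to-$p$ power of it lies in $\Lambda$. An element that is compact modulo the centre is uniquely of the form $\gamma\exp Y$, where $\gamma$ is topologically semisimple and $Y$ is a topologically nilpotent element of the Lie algebra of
$$J=Z_G(\gamma)^\circ .$$
The letters $\gamma,Y,J$ keep this meaning throughout. Our class functions vanish on all other elements.

We normalize class field theory so that uniformizers correspond to $\sigma$. We normalize Tate–Nakayama duality so that the cocycle $\sigma\mapsto b$ corresponds to the Kottwitz invariant of $b$ [Ko97]. The other normalizations relabel parameters or replace $s$ by $s^{-1}$, which does not affect the deduction of Theorem A.

### 2.2 The group $\mathcal S$

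A *torus of $\varphi$* is a maximal torus $\hat T\subset\hat G$ normalized by $\varphi(W_F)$. It is dual to an elliptic torus $T$, which comes with a stable class of embeddings into $G^*$ and into $G$. All embeddings are taken in this class.

Let $\bar S$ be the centralizer in $\hat G_{ad}$ of the projection of $\varphi$. It is finite. Lift the inner twist to a rigid inner twist of $G^*_{sc}$, which gives a character of $Z(\hat G_{sc})$. Pushing out the preimage of $\bar S$ in $\hat G_{sc}$ along this character gives
$$1\to U(1)\to\mathcal S\to\bar S\to1.$$
We write $s\in\hat T$ if the image of $s$ lies in $\hat T_{ad}$. In that case $\langle s,\operatorname{inv}(j^*,j)\rangle$ is defined for embeddings $j^*:T\to G^*$ and $j:T\to G$.

**Product rule.** Let $s_1\cdots s_k=1$ in $\mathcal S$, with $s_i\in\hat T_i$. Let $j_i=\operatorname{Ad}(g_i)j_i^*$ with $g_i\in G^*_{sc}$. Let $u$ be a cochain in $G^*_{sc}$ defining the twist. Then $\varsigma\mapsto(g_i^{-1}u(\varsigma)\varsigma(g_i))_i$ is a Galois cocycle in the torus
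$$U=\Big(\prod T_{i,sc}\Big)\big/Z(G_{sc}).$$
Lifts of the $s_i$ to $\hat G_{sc}$ with product $1$ define an element of $\hat U^\Gamma$. The Tate–Nakayama pairing of these two objects equals $\prod\langle s_i,\operatorname{inv}(j_i^*,j_i)\rangle$, by functoriality of the pairing of [K16].

So $\mathcal S$ can be described without the rigidification. An element of $\mathcal S$ is an element of $\bar S$ together with a function of $(j^*,j)$ obeying the rule for $k=2$. The rule for $k=3$ is the group law. The pairings attached to $(G,z)$ obey the same rule, so we get a homomorphism $\pi_0(S_\varphi^+)\to\mathcal S$ that preserves pairings.

For $s\in\mathcal S$, write $s\varphi s^{-1}=a_s\varphi$ with $a_s\in Z^1(W_F,Z(\hat G_{sc}))$. Let $\omega_s$ be the corresponding character of $G_{ad}(F)$. It is trivial on $G(F)$ when $s$ comes from $S^+_\varphi$.

### 2.3 The functions $\Theta^s_{T,X}$

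Let $\hat T$ be a torus of $\varphi$. Tame $\chi$-data factor $\varphi$ through ${}^LT$ and so give a character $\theta_\chi$ of $T(F)$. Call a regular $X\in\mathfrak t^*(F)$ *adapted* if $\theta_\chi(\exp Y)=\psi\langle X,Y\rangle$ on $\mathfrak t_{0+}$. Put $a_\alpha=\langle X,H_\alpha\rangle$.

For $\gamma\in jT(F)$, regarded as an element of $T(F)$, put
$$\vartheta(j,\gamma,X)=e(G)e(J)\,\epsilon(T_G-T_J)\,\theta_\chi(\gamma)\prod_{\substack{\alpha\bmod\Gamma\\ \alpha(\gamma)\ne1}}\chi_\alpha\Big(\frac{\alpha(\gamma)-1}{a_\alpha}\Big).$$
Here $T_G$ is the complexified character module of a minimal Levi subgroup of the quasi-split form, and $\epsilon$ is the root number for $\psi$. The product does not depend on the $\chi$-data [K19, §4.6].

Fix a pinning of $G^*$. Let $j_X:T\to G^*$ be the embedding whose splitting invariant for $(a_\alpha)$ is trivial [LS, §2.3]. It is the embedding that puts $X$ in the Kostant section [Ko99]. For $s\in\hat T$ define
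$$\Xi_s(j,\gamma,X)=\langle s,\operatorname{inv}(j_X,j)\rangle\,\vartheta(j,\gamma,X),$$
$$\Theta^s_{T,X}(\gamma\exp Y)=\sum_j\Xi_s(j,\gamma,X)\,\hat\beta_{jX}(Y).\tag{2.1}$$
The sum runs over the $J_{sc}(F)$-classes of embeddings with $\gamma\in jT$. The function $\hat\beta_{jX}$ is the Fourier transform of the measure $|\mathrm{disc}_J(X)|^{1/2}dg/dt$ on the $J_{sc}(F)$-orbit of $jX$.

For $h\in G_{ad}(F)$ and $u\in\mathcal S$ we have
$$\Xi_s({}^hj,{}^h\gamma,X)=\omega_s(h)^{-1}\,\Xi_s(j,\gamma,X),\tag{2.2}$$
$$\Xi_{usu^{-1}}(j\circ u^{-1},\gamma,uX)=\omega_u(\gamma)^{-1}\,\Xi_s(j,\gamma,X).\tag{2.3}$$
The first is the compatibility of the Langlands and Tate–Nakayama pairings for $T_{sc}\to T_{ad}$ [KS, Appendix A]; the sign can be read off from an unramified torus. The second is transport of structure along $u\varphi u^{-1}=a_u\varphi$.

**Theorem 2.1** ([FKS, Theorems 4.3.5 and 4.4.4]). *Let $X\in\mathfrak s^*(F)$ be adapted, with $|a_\alpha|\ge1$ for all roots.*

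1. *The character of $\pi_j$ is the part of $\Theta^1_{S,X}$ indexed by the $G(F)$-conjugates of $j$.*
2. *If $s\in S_\varphi^+$ lies over $\hat S^\Gamma$, then $S\Theta_{\varphi^H}$ transfers to $e(G)\Theta^s_{S,X}$.*

In [FKS] the base point is the embedding for which $\pi_j$ is $\mathfrak w$-generic. By [MW, Sh, Ko99] it is $j_X$, for a pinning determined by $(\mathfrak w,\psi)$. We use this pinning.

### 2.4 The torus of $s$

Put $\hat G^0=Z_{\hat G}(\varphi(P_F))$. By [K, §4.1], the group $Z_{\hat G}(\varphi(I_F))^\circ$ is the torus $(\hat S^{I_F})^\circ$, and its centralizer in $\hat G^0$ is $\hat S$.

Let $\Omega=\bar S/\hat S_{ad}^\Gamma$, a subgroup of the Weyl group of $\hat S$. For a subgroup $\Omega'\subset\Omega$, put
$$\hat L_{\Omega'}=Z_{\hat G^0}\big((\hat S^{I_F,\Omega'})^\circ\big).$$
This Levi subgroup is normalized by $\varphi(W_F)$ and contains the preimage of $\Omega'$. Dually, $L_{\Omega'}$ is the centralizer in $G^0$ of the unramified torus $(S^{I_F,\Omega'})^\circ$.

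Write $L_s$ when $\Omega'$ is generated by the image of $s$, and put $\hat T_s=Z_{\hat L_s}(s)^\circ$. This is the construction of $\hat S$ carried out inside $Z_{\hat G}(s)^\circ$. So $\hat T_s$ is a torus of $\varphi$ containing $s$. For $s\in S_\varphi^+$ it is Kaletha's torus for $\varphi^H$.

A Howe factorization gives a character $\phi$ of $G^0(F)$, represented by a central element $X_+\in\mathfrak g^{0*}$. For $L=L_{\Omega'}$, choose a central $X_c\in\mathfrak l^*$ of depth zero such that $\langle X_c,H_\alpha\rangle$ is a unit for all roots of $G^0$ outside $L$. Put $X^0=X_++X_c$. Taking $L=L_s$, define
$$\Theta^s=\text{the average of }\Theta^s_{T_s,X}\text{ over }X\in X^0+\mathfrak t^*_{s,0+}.$$

**Proposition 2.2.** *Let $s\in S_\varphi^+$, and let $X\in X^0+\mathfrak t^*_{s,0+}$ be regular. Then $S\Theta_{\varphi^H}$ transfers to $e(G)\Theta^s_{T_s,X}$. In particular it transfers to $e(G)\Theta^s$.*

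*Proof.* We may choose the $z$-pair to be trivial on $P_F$. Indeed, its restriction to $P_F$ is an equivariant central homomorphism. This extends to a cocycle on $W_F$, because $P_F$ has a complement, and so it can be twisted away.

Put $T=T_s$. No root of $H$ is a root of $L_s$, so $|a_\alpha|\ge1$ for all roots of $H$. By Theorem 2.1(1), $S\Theta_{\varphi^H}$ is the function $\Theta^1_{T,X}$ formed on $H$.

Let $\lambda=p^N$ with $N$ large and divisible. Multiply $\varphi$ and $\varphi^H$ by the $\hat T$-valued parameter of the character
$$\gamma\exp Y\mapsto\psi\langle X/\lambda-X,Y\rangle$$
of $T(F)$. The endoscopic datum does not change. Since $X$ is $G$-regular, the new parameters are regular, Kaletha's torus for both is $T$, and $X/\lambda$ is adapted. So Theorem 2.1(2) applies to $s$.

Evaluate the resulting identity of normalized characters at $\gamma\exp(\lambda Y)$. None of its ingredients is changed by the rescaling:

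- The function $|\mathrm{disc}_J(Y)|^{1/2}\hat\beta_X(Y)$ is invariant under $(X,Y)\mapsto(X/\lambda,\lambda Y)$.
- We may take $\lambda$ to be a square with all $\chi_\alpha(\lambda)=1$. Then $j_X$ and $\vartheta$ are unchanged.
- The transfer factor without $\Delta_{IV}$ is invariant under $Y\mapsto\lambda Y$. Indeed, $\Delta_I$ and $\Delta_{III_1}$ depend only on the tori, and $\Delta_{III_2}$ is a tame character. Each argument of $\Delta_{II}$ changes by a factor in $\{1,\lambda\}(1+\mathfrak p)$.

We obtain the asserted identity at $\gamma\exp Y$. ∎

### 2.5 Reduction to a statement about operators

An *$\omega$-intertwiner* of $\Pi$ is an operator $I$ with $\Pi(g)I=\omega(g)I\,\Pi(g)$. Write $\Theta_I=\operatorname{tr}(I\,\Pi(\cdot))$. Nonzero twisted characters of inequivalent irreducible supercuspidal representations are linearly independent on the elliptic set, by the orthogonality relations for $\ker\omega$.

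**Theorem B.** *There are $\omega_s$-intertwiners $I_s$ of $\Pi$, for $s\in\mathcal S$, such that $U(1)$ acts by scalar multiplication, $I_{ss'}=I_{s'}I_s$, and $\Theta_{I_s}=\Theta^s$ on the regular elliptic set.*

*Proof that Theorem B implies Theorem A.* The group $\pi_0(S_\varphi^+)$ acts on the right on the multiplicity space of each $\pi$ in $\Pi$. Let $\rho_\pi$ be the transposed representation. Then
$$\sum_\pi\operatorname{tr}\rho_\pi(s)\Theta_\pi=\Theta^s\tag{2.4}$$
on the elliptic set.

By [A96, §6], the transfer of a stable combination of supercuspidal characters from an elliptic endoscopic group is a combination of elliptic tempered characters. Such a combination is determined by its elliptic values. So Proposition 2.2 gives (2.4) everywhere, and with it the endoscopic identity.

Now compare the constant terms of the local expansions of (2.4) at $1$ [HC]. On the left we get a nonzero multiple of $\sum d(\pi)\operatorname{tr}\rho_\pi(s)$, where $d(\pi)$ is the formal degree. On the right we get a multiple of $\sum_j\langle s,\operatorname{inv}(j_X,j)\rangle$, where $j$ runs over a torsor under $H^1(F,T_{s,sc})$. This sum vanishes unless $s$ is central in the dual group. Hence every member of $\operatorname{Irr}(\pi_0(S_\varphi^+),z)$ occurs in some $\rho_\pi$.

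By [K, §§4.4–4.6], this set has the same cardinality as $\Pi_\varphi(G)$, and the sum of the dimensions of its members is the length of $\Pi$. That length is $\sum\dim\rho_\pi$. So the $\rho_\pi$ are irreducible and distinct. Uniqueness follows from the linear independence of characters.

Finally, on $G^*$ compare the coefficients of the regular nilpotent orbit attached to $\mathfrak w$. By [MW, Sh, Ko99] this gives
$$\sum_{\pi\ \mathfrak w\text{-generic}}\operatorname{tr}\rho_\pi(s)=1\quad\text{for all }s,$$
which is the last assertion. ∎

The rest of the paper proves Theorem B.

## 3. Levi subgroups

Let $\hat M$ be a Levi subgroup that contains a torus of $\varphi$ and is normalized by $\varphi(W_F)$. Let $M^*$ be its quasi-split dual. Choose tame $\chi$-data for the nonzero weights of $Z(M^*)^\circ$ on $\mathfrak g$. They give an embedding ${}^LM\to{}^LG$ through which $\varphi$ factors. With inflated $\chi$-data, the characters $\theta_\chi$ are the same for $M$ and for $G$ [KDC, §6].

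Choose a central $X^0\in\mathfrak m^*(F)$ with $a^0_\alpha=\langle X^0,H_\alpha\rangle\neq0$ for the roots outside $M$. The rational points $\xi\in\mathfrak g^*$ of its geometric orbit have centralizers $M_\xi$, which are inner twists of $M^*$. If $\hat T\subset\hat M$, an embedding $j:T\to G$ lands in $M_\xi$ for $\xi=jX^0$.

**Lemma 3.1.** *The part of $\mathcal S$ lying over $\hat M$ maps homomorphically to $\mathcal S(M_\xi)$, in such a way that*
$$\Xi^G_s(j,\gamma,X)=\varepsilon_{G/M}(\gamma)\,\Xi_s^{M_\xi}(j,\gamma,X)\prod_\alpha\operatorname{sgn}_\alpha(a_\alpha/a_\alpha^0).$$
*Here $\operatorname{sgn}_\alpha$ is the quadratic character of $F_\alpha/F_{\pm\alpha}$. The product runs over the symmetric orbits outside $M$ for which exactly one of $\alpha(\gamma)$ and $\alpha^\vee(s)$ differs from $1$. The factor $\varepsilon_{G/M}(\gamma)$ is independent of $s$, $T$ and $X$.*

*Proof.* First use the $a$-data $a_\alpha$ inside $M$ and $a^0_\alpha$ outside. Make $M$ standard over $\bar F$. Write the Galois action on $T$ as $w_M(\varsigma)u(\varsigma)\varsigma$, where $u(\varsigma)\varsigma$ preserves the simple roots of $M$.

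The lengths of $w_M$ and $u$ add. So the cocycle of [LS, §2.3] for $G$ is the product of the cocycle for $M$ with
$$m^0(\varsigma)=\prod_{\alpha>0,\ (u\varsigma)^{-1}\alpha<0}\alpha^\vee(a^0_\alpha)\cdot n(u(\varsigma)),$$
where $n(\cdot)$ is the Tits lift. The first factor is central in $M$, so $m^0(\varsigma)\varsigma$ preserves the pinning of $M$. The cocycle $m^0$ does not depend on $T$, and it is a coboundary in $G_{sc}^*$ by Kneser's theorem.

This gives an embedding $M^*\to G^*$ that carries base points to base points. The homomorphism of the lemma is the one from §2.2, applied to the preimage of $M_\xi$ in $G_{sc}$.

With these $a$-data, $\vartheta^G/\vartheta^M$ equals
$$\varepsilon_{G/M}(\gamma)=\frac{e(G)e(J)}{e(M_\xi)e(J_\xi)}\,\epsilon(T_G-T_J-T_M+T_{J_\xi})\prod_{\substack{\alpha\notin M,\ \bmod\Gamma\\ \alpha(\gamma)\ne1}}\chi_\alpha\Big(\frac{\alpha(\gamma)-1}{a^0_\alpha}\Big),$$
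where $J_\xi=J\cap M_\xi$. Group the roots by their restrictions to $Z(M)^\circ$. Since the $\chi$-data are inflated, this shows that the expression does not depend on the maximal torus of $J_\xi$.

Finally, replace $a^0_\alpha$ by $a_\alpha$. This multiplies $\vartheta$ by $\operatorname{sgn}_\alpha(a_\alpha/a^0_\alpha)$ when $\alpha(\gamma)\ne1$. It multiplies the pairing by the same sign when $\alpha^\vee(s)\ne1$ [LS, §3.2]. ∎

We use the lemma in two cases.

**The case $M=L=L_{\Omega'}$.** Take Kaletha's $\chi$-data outside $G^0$ and unramified $\chi$-data inside. Consider the elements $X$ that define $\Theta^s$, for $s$ over $\Omega'$. The ratio $a_\alpha/a^0_\alpha$ lies in $1+\mathfrak p$ outside $G^0$. For roots of $G^0$ outside $L$ it is a unit, and these roots are not ramified symmetric. So all the signs are $1$.

Moreover $\varepsilon_{G/L}=\varepsilon_{G/G^0}\,\varepsilon_{G^0/L}$, and
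$$\varepsilon_{G^0/L}(\gamma)=(-1)^{r(G^0)+r(L)+r(J\cap G^0)+r(J\cap L)},\tag{3.1}$$
where $r$ is the $F$-rank. To see this, note that the $\chi$-factors are $1$ and that $e(G)=(-1)^{r(G^*)-r(G)}$. Also, since $\psi$ has conductor $\mathfrak p$, tame orthogonal representations $V,V'$ with the same restriction to inertia satisfy
$$\epsilon(V-V')=(-1)^{\dim V^\Gamma-\dim V'^\Gamma}.$$

**The case $M=J$.** Suppose that $G$ has connected centre, that $\gamma\in Z(M)(F)$ has centralizer $M$, and that $\hat M\supset Z_{\hat G}(s)^\circ$. The product of signs is then empty. Also $\theta_\chi(\gamma)$ is the value of the central character of the parameter of $M$. Hence, for embeddings that restrict to the identity on $Z(J)$,
$$\Xi_s(j,\gamma,X)=C\cdot\langle s,\operatorname{inv}(j_X^J,j)\rangle_J,\tag{3.2}$$
with $C$ independent of $T$, $j$ and $X$.

**Lemma 3.2.** *Suppose $L_\Omega=G$, and write $G_{ad}=\prod\operatorname{Res}_{F_i/F}G_i$ with $G_i$ absolutely simple. Then each $G_i$ is an inner twist of $PGL_n$ (put $\eta=1$) or of an unramified $PU_n$ with $n\ge3$ (put $\eta=-1$). Moreover:*

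- *$q_i\equiv\eta\pmod n$;*
- *the parameter of $G_{i,sc}$ is tame and sends $\tau$ to $\operatorname{diag}(1,\zeta,\dots,\zeta^{n-1})$, with $\zeta$ a primitive $n$-th root of unity;*
- *its group $\Omega$ is generated by an $n$-cycle.*

*If $L_s=G$, then each component of $s$ maps to a generator.*

*Proof.* We have $G^0=G$, so the projected parameter is tame. By Shapiro's lemma we may consider a single factor.

The automorphism $\varphi(\tau)$ has a torus as its connected centralizer. It therefore corresponds to an interior point of a possibly twisted alcove, and the component group of its centralizer acts by symmetries of that alcove [Re].

The hypothesis says that $\Omega$ fixes no nonzero vector. So it is transitive on the vertices of the affine diagram. The only connected affine diagrams with a transitive symmetry group are the untwisted diagrams of type $A$, and the point must be the barycentre. The same argument applies to the group generated by $s$ when $L_s=G$.

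Frobenius commutes with the $n$-cycle, so it acts on $X^*(\hat S)$ as $\eta$ times a power of that cycle. The relation $\sigma\tau\sigma^{-1}=\tau^{q_i}$ now gives $q_i\equiv\eta$. ∎

**Reduction to standard pairs.** Call $(G,\varphi)$ *standard* if $G$ is an inner twist of $GL_n\times GL_1$ or of the unramified $GU_n$, and $\varphi$ is a bounded tame lift of a parameter as in Lemma 3.2.

The objects $\mathcal S$ and $\Xi_s$ are compatible, term by term, with four operations:

- products;
- tame restriction of scalars;
- homomorphisms inducing an isomorphism on $G_{sc}$;
- twists of $\varphi$ by central cocycles.

By Theorem 2.1(1), so is $\Pi$. A change of pinning multiplies $\Xi_s$ by a character of $\mathcal S$.

If $L_\Omega=G$, let $\tilde G$ be the product of restrictions of scalars of standard groups that has adjoint group $G_{ad}$. The group $G\times_{G_{ad}}\tilde G$ surjects onto $G$ on $F$-points. The two parameters that it inherits differ by a central cocycle. So in this case Theorem B reduces to standard pairs. The same holds for Proposition 4.1 below.

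## 4. Coxeter elements

Call $s$ *Coxeter* if $L_s=G$. In this section $s$ is Coxeter and $\omega=\omega_s$.

### 4.1 Densities

The following definitions apply whenever $G=G^0$. We have $\Pi=\bigoplus_x\Pi_x$, where $x$ runs over the vertices of the building and $\Pi_x$ is the space of $G_{sc}(F)_{x,0+}$-invariants. For an $\omega$-intertwiner $I$, put $f_x=\operatorname{tr}(I\,\Pi(\cdot)\mid\Pi_x)$.

A *density* for $f_x$ is an equivariant family of functions $D_x(\gamma,\cdot)$ on $(X_++\mathfrak j^*_{x,0})/\mathfrak j^*_{x,0+}$ such that
$$f_x(\gamma\exp Y)=\int D_x(\gamma,Z)\,\psi\langle Z,Y\rangle\,dZ$$
for all topologically nilpotent $Y\in\mathfrak j_{x,0}$.

Put $J^1=J(F)\cap\ker\omega$. Let $\hat\mu^J(\cdot,Y)$ be the Fourier transform of the orbital integral of $Y$ over $J^1$. For regular elliptic $\gamma\exp Y$, the Frobenius formula reads
$$\Theta_I(\gamma\exp Y)=\sum_{x=\gamma x,\ \bmod J^1}\frac1{\operatorname{vol}J^1_x}\int D_x(\gamma,Z)\,\hat\mu^J(Z,Y)\,dZ.\tag{4.1}$$

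**Proposition 4.1.** *There is an $\omega$-intertwiner $I_s$ of $\Pi$, with densities $D_x$, satisfying the following.*

**(a)** *The function $f_x(\gamma\,\cdot)$ on the unipotent elements of $\mathsf J$ is cuspidal, meaning that all its proper Lusztig restrictions vanish. If $D_x(\gamma,Z)\neq0$, then $Z-X^0$ reduces to a regular nilpotent element, $x$ is a vertex of $J_{\breve F}$, and $Z(J)/Z(G)$ is anisotropic.*

**(b)** *If $\omega$ is trivial on $T'_{ad}(F)$ for a maximal torus $T'$, then $T'$ is an image of $T_s$. For regular elliptic $Z$,*
$$\sum_xD_x(\gamma,Z)=\frac{|\mathrm{disc}_J(Z)|^{-1/2}}{\operatorname{vol}\mathfrak t^*_{s,0+}}\sum_{j:\ Z\in j(X^0+\mathfrak t^*_{s,0+})}\Xi_s(j,\gamma,j^{-1}Z).\tag{4.2}$$

**(c)** *If $X\in X^0+\mathfrak t^*_{s,0+}$ is regular and $\gamma\in jT_s$, then $D_x(\gamma,jX)$ is a nonnegative multiple of $\Xi_s(j,\gamma,X)$.*

For the proof we may assume that $(G,\varphi)$ is standard and that $X^0=0$. Let $w$ be the image of $s$ in $\Omega$, and put $c=\varphi(\tau)\in\hat S$.

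### 4.2 A model

Over $\breve F$ we have $G^*=GL_n\times GL_1$. Its Frobenius $\sigma_1$ is $\sigma$ if $\eta=1$. If $\eta=-1$ it is
$$\sigma_1(g,y)=\big(\sigma(y)\,\sigma(g^\dagger)^{-1},\ \sigma y\big),$$
where $\dagger$ is reflection in the antidiagonal.

Fix a root of unity $\delta$ with $\sigma\delta=\eta\delta$. Pin $G^*$ by $\delta\sum E_{i+1,i}$, and identify $\mathfrak{sl}_n$ with its dual by the trace form.

Call a matrix *Hessenberg* if its subdiagonal entries are $1$ and all lower entries are $0$. Each Hessenberg matrix is conjugate, by a unique upper unipotent matrix, to a point of the Kostant section $\mathrm{Kos}$. We choose $\mathrm{Kos}$ stable under $\sigma$ and $\dagger$, so that $\delta\,\mathrm{Kos}$ is rational.

Let $P$ be the matrix with $Pv_i=v_{i+1}$ for $i<n$ and $Pv_n=\varpi v_1$, and let $T=Z(P)$. The Galois group permutes the eigenlines of $s$. The element $\tau$ acts by an $n$-cycle, and $\sigma$ acts by an affine map of slope $\eta$. After multiplying $\varpi$ by a root of unity, this agrees with the action on the eigenvalues of $P$. We then identify $T_s$ with $T$.

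Suppose $\omega$ is trivial on $T'_{ad}(F)$. Then $a_s$ is the coboundary of some $s'\in\hat T'_{sc}$. As $a_s(\tau)$ has order $n$, the element $s'$ is regular and conjugate to $s$. The conjugation is a Galois-equivariant isomorphism $\hat T'\to\hat T_s$. This proves the first assertion of (b).

Since $X_*(T)_{I_F}=\pi_1(G)$, all embeddings of $T$ in a given inner twist are rationally conjugate. The same holds inside the centralizers $J$.

Put $R=\{r\in\mathbb Z: n\mid(1-\eta)r\}$, and for $r\in R$ put
$$b_r=(P^r,\ \varpi^{(1-\eta)r/n}).$$
These elements, for $r\in R/n\mathbb Z$, represent $T(F)/Z_G(F)T(F)_{0+}$. Let $G_r$ be the inner twist with Frobenius $\operatorname{Ad}(b_r)\sigma_1$, and let $j_1:T\to G_r$ be the inclusion.

Put $m=\gcd(n,r)$ and $d=n/m$. Let $x_r$ be the facet of the standard alcove whose vertices are indexed by $m\mathbb Z/n\mathbb Z$. It is a vertex of $G_r$. Its connected reductive quotient is $\mathsf G=GL_m^d\times GL_1$, and we pin this by the reduction $N$ of $\delta P$.

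### 4.3 The $\omega$-stable members of the packet

Since $c$ has connected centralizer, the $\pi_j$ are irreducible and distinct. Twisting by $\omega$ permutes them through $w$.

Pairs consisting of an inner twist and an embedding of $S$ are classified by
$$H^1(F,S_{ad})=(X_*(S_{ad})\otimes\mathbb Q/\mathbb Z)^\sigma .$$
The invariant of a pair is the position of its vertex in the apartment of $S_{\breve F}$. The $w$-fixed positions are $\frac an(0,1,\dots,n-1)$ with $a\in R/n\mathbb Z$.

For $\eta=1$ there is one such position on each inner twist. For $\eta=-1$ they are the hyperspecial vertex and, if $n$ is even, the vertex with two blocks of size $n/2$. So the $\omega$-stable members are indexed by $r\in R/n\mathbb Z$, and $\pi_r$ lives on $G_r$ with vertex $x=x_r$.

Write $\pi_r=\text{c-Ind}_{G(F)_x}^{G(F)}\Sigma$. Then
$$\Sigma=\bigoplus_{i\bmod d}b_m^i\,\Sigma^\circ,$$
where $\Sigma^\circ$ is the irreducible Deligne–Lusztig representation of $(\mathsf S,\theta)$, for an embedding $j_S$ of $S$. Let $W\subset\Sigma$ be the Whittaker space for the upper unipotent group $\mathsf U$ and the character $\psi\langle N,\log u\rangle$. It contains one line in each summand.

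A nonzero $\omega$-intertwiner $I$ of $\pi_r$ permutes the summands. So there is a unique $r'\in m\mathbb Z/n\mathbb Z$ such that $I\gamma$ preserves $\Sigma^\circ$, where
$$\gamma=b_{r'}.$$
The function $f_x$ is supported on $\gamma Z_G(F)G(F)_{x,0}$. Since $I\gamma$ commutes with $b_m$, it acts on $W$ by a nonzero scalar $\mu$.

Let $\mathsf C$ be the centre of $\mathsf G$, so that $X_*(\mathsf C)\subset X_*(S)$. The representation $\gamma\Sigma^\circ\cong\Sigma^\circ\otimes\omega^{-1}$ belongs to $(\mathsf S,w^{-1}\theta)$. Hence $\gamma$ acts on $\mathsf C$ as $w^{-1}$.

Put $b=b_r$. Write $b=\nu(\varpi)\bar b$ and $\gamma=\beta(\varpi)\bar\gamma$, where $\bar b,\bar\gamma$ are permutation matrices and $\nu,\beta\in X_*(\mathsf C)$. The rationality of $\gamma$ gives
$$(1-w^{-1})\nu=(1-\sigma)\beta,\tag{4.3}$$
where $\sigma$ denotes the Frobenius of $X_*(S)$.

We also need the following formula. It holds for any twisted intertwiner $I$, any density, and any power $\gamma_1$ of $b_m$:
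$$\operatorname{tr}(I\gamma_1\mid W)=q^{-\operatorname{rk}\mathsf j/2}\sum_{Z\in\delta\,\mathrm{Kos}(\mathsf j)}D_x(\gamma_1,Z).\tag{4.4}$$
Here $\mathsf j$ is the centralizer of $\gamma_1$. To prove it, average $f_x(\gamma_1u)\,\psi\langle -N,\log u\rangle$ over $\mathsf U$. By the Jordan decomposition we may average over $\mathsf U^{\gamma_1}$ instead. Fourier inversion then gives $|\mathsf j|^{-1/2}$ times the sum of $D_x$ over $\delta$ times the Hessenberg matrices. The group $\mathsf U^{\gamma_1}$ acts freely on these, with quotient $\delta\,\mathrm{Kos}$.

### 4.4 Proof of Proposition 4.1

*Support.* Extend $Y\mapsto f_x(\gamma_1\exp Y)$ from the nilpotent cone of $\mathsf j$ to a function invariant under translation by the Lie algebra of the centre of $G$, and by zero elsewhere. Here $\gamma_1$ is any topologically semisimple element fixing $x$. Let $D_x$ be its Fourier transform.

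On $\mathsf G(\mathbb F_q)$ we have $\omega(g)=\hat\omega(g_{sc}^{-1}\sigma g_{sc})$, where $\hat\omega$ is a faithful character of $\mu_n$.

Let $\mathsf A$ be a rational maximal torus in the centralizer of a pair $(\gamma_1,Z)$. It consists of the factor $GL_1$ and the scalings of the summands in a decomposition of the graded lattice chain into indecomposable $(\gamma_1,Z)$-modules. Let their dimensions be $n_1,\dots,n_l$. The identity component of $\mathsf A\cap SL_n$ contains $\mu_{n/\gcd(n_i)}$. By Lang's theorem, $\omega$ is nontrivial on $\mathsf A(\mathbb F_q)$ unless $l=1$.

By equivariance, $D_x(\gamma_1,Z)\ne0$ therefore forces $l=1$. Then $\gamma_1$ permutes the $d$ blocks transitively, $\gamma_1^d$ is central, and $Z$ is regular nilpotent. The same argument, applied to the centres of the proper Levi subgroups of $\mathsf J$, proves cuspidality. This gives (a). By (4.4) it also gives $\gcd(r',n)=m$.

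*Which terms occur.* Both sides of (4.2) are $\omega$-equivariant and have the same central character. So it suffices to check (4.2) at pairs $(b_{r''},Z)$ with $Z\in\mathfrak t_{0+}$.

The sum on the right runs over the rational Weyl group of $T$. This group is realized by $\mathcal U=\langle c\rangle\cap\bar S$, which has order $|R/n\mathbb Z|$. By (2.3), the terms are all equal if
$$[u,s]\,\omega_u(b_{r''})=1\quad\text{for all }u\in\mathcal U,\tag{4.5}$$
and otherwise they sum to zero. Here $[u,s]\in U(1)\subset\mathcal S$. Taking commutators with $s$ identifies $\mathcal U$ with $Z(\hat G_{sc})^\Gamma$. So for each $r''$, condition (4.5) holds on exactly one inner twist.

It holds for $r''=r'$ on $G_r$. Indeed, (4.3) gives
$$[u,s]=u\big((1-w^{-1})\nu\big)=u\big((1-\sigma)\beta\big)=\omega_u(\gamma)^{-1}.$$

It follows that $r\mapsto r'$ is a bijection of $R/n\mathbb Z$. For $\eta=1$ this is because the twists $G_r$ are distinct. For $\eta=-1$ it is because $\gcd(r',n)=\gcd(r,n)$. So either both sides of (4.2) vanish, or we are at $\gamma=b_{r'}$ on $G_r$ and only $\pi_r$ contributes.

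*The remaining case.* Here $J$ is quasi-split, and $J_{\breve F}=GL_m(\breve F[P^m])\times GL_1$. After conjugation we may take $Z\in\delta\,\mathrm{Kos}(\mathfrak j)$. By (3.2), the right side of (4.2) is
$$|\mathrm{disc}_J(Z)|^{-1/2}\,q\,|R/n\mathbb Z|\;\Xi_s(j_1,\gamma,\delta P).$$

Consider the $\gamma$-fixed vertices in $G(F)x$. Each can be moved by $J(F)$ into the closed standard alcove, where it is one of the $b_ix$ with $i\in R/m\mathbb Z$. So they form a single $J(F)$-orbit.

Elements of $\mathfrak j_{x,0}$ with regular reduction and equal characteristic polynomials are $J(F)_{x,0}$-conjugate. Also $\omega$ is trivial on the centralizer of $Z$. So the left side of (4.2) is $A(Z)\,D_x(\gamma,N)$, where $A(Z)$ counts the vertices of this orbit at which $Z$ is integral with regular reduction.

The characteristic polynomial map is smooth on the regular locus. By the Weyl integration formula, $|\mathrm{disc}_J(Z)|^{1/2}A(Z)$ is therefore independent of $Z$. At $Z=\delta P$ the vertices are the $b_ix$, and $|\mathrm{disc}_J(Z)|=q^{1-m}$. So this constant is $q^{(1-m)/2}|R/n\mathbb Z|/d$.

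By (4.4), $D_x(\gamma,N)=q^{(m+1)/2}d\mu$. The left side of (4.2) is thus
$$|\mathrm{disc}_J(Z)|^{-1/2}\,q\,|R/n\mathbb Z|\;\mu .$$

Hence (b) and (c) hold if we normalize $I_s$ on $\pi_r$ by
$$I_s\gamma\big|_W=\Xi_s(j_1,\gamma,\delta P),\tag{4.6}$$
and let it be zero on the other members of the packet. ∎

## 5. Induction

Let $L=L_{\Omega'}$. Starting from the spaces $\Pi^{L_\xi}_x$, apply Lusztig induction to $G^0(F)_x$, twisting by $\phi^{-1}$ before and by $\phi$ after. Deligne–Lusztig cohomology for a non-singular character is concentrated in one degree [K, §2.6]. By transitivity, the same is true of this Lusztig induction. Then apply the twisted Yu construction.

This defines an additive functor $\mathrm{Ind}$. It is transitive, it commutes naturally with twisting by the $\omega_s$, and by [K, §4.4]
$$\Pi=\bigoplus_{\xi\bmod G(F)}\mathrm{Ind}\,\Pi^{L_\xi}.$$

**Proposition 5.1.** *Let $L=L_s$, and let $I_\xi$ be the operator of Proposition 4.1 for $L_\xi$. Then $\bigoplus\mathrm{Ind}(I_\xi)$ has twisted character $\Theta^s$ on the regular elliptic set.*

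*Proof.* **Step 1: Lusztig induction.** We use two facts.

- The character formula [DM, Proposition 2.6]. For unipotent $u\in\mathsf J$,
$$R_{\mathsf L}^{\mathsf G}f(\gamma u)=\sum_gR^{\mathsf J}_{\mathsf J\cap{}^g\mathsf L}\big({}^gf(\gamma\,\cdot)\big)(u).$$
Here $\mathsf G$ and $\mathsf L$ may be disconnected, and $g$ runs over the rational $(\mathsf J,\mathsf L)$-double cosets with $\gamma\in{}^g\mathsf L$.
- Letellier's theorem [Le, §6.2]. For large $p$ and $q$, Lusztig induction of *cuspidal* functions on Lie algebras commutes with the unitary Fourier transform, up to $(-1)$ to the sum of the $\mathbb F_q$-ranks.

For $\omega$-equivariant functions, we apply these facts to the simply connected covers and extend by equivariance.

For a function supported on elements whose semisimple part has the Levi subgroup as its centralizer, Lusztig induction is ordinary induction. By Proposition 4.1(a) and (3.1), the induced operator on $G^0(F)_x$ therefore has the density
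$$(\gamma,Z)\mapsto\sum_{g}\omega(g)^{-1}\,\varepsilon_{G^0/L}(\gamma^g)\,D_{\xi,x}(\gamma^g,Z^g).\tag{5.1}$$
Here $g$ runs over $G^0(F)_x/L_\xi(F)_xG^0(F)_{x,0+}$, and $D_{\xi,x}$ is extended by zero on the reductions.

**Step 2: Yu's construction.** Let $G^0\subset G^1\subset\dots$ be the twisted Levi sequence, with depths $r_i$. Let $\kappa$ be the twisted Weil–Heisenberg representation of Yu's group $K$, and let $V$ be its symplectic space.

Every topologically semisimple element of $K$ is conjugate under the pro-$p$ radical to an element $\gamma\in G^0(F)_x$. The conjugating element is unique up to $J(F)$ and $G^0(F)_{x,0+}$. Put $J^i=J\cap G^i$ and
$$\mathfrak k=\bigoplus_i(\mathfrak j^{i+1}\cap\mathfrak j^{i\perp})_{x,r_i/2},\qquad \operatorname{tr}\kappa(\gamma)=\varepsilon_x(\gamma)\,\phi(\gamma)\,|V^\gamma|^{1/2}.$$
The second equation defines the sign $\varepsilon_x(\gamma)$.

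Write $V=V^\gamma\oplus V'$, and let $u\in K\cap J(F)$ be topologically unipotent. Then $\gamma u$ fixes no nonzero vector of $V'$, so its Weil character on $V'$ is a fourth root of unity [Ge]. This value is congruent to the value at $\gamma$ modulo a prime above $p$, and hence equal to it. Thus
$$\operatorname{tr}\kappa(\gamma u)=\varepsilon_x(\gamma)\,\phi(\gamma)\operatorname{tr}\kappa_J(u),$$
where $\kappa_J$ is the Weil–Heisenberg representation for $J$.

Choose a $u$-stable Lagrangian in $V^\gamma$. On the pro-$p$ group generated by $u$ and the radical, $\kappa_J$ is then induced from $\psi\langle X_+,\log(\cdot)\rangle$. By Kirillov's formula [Ho], $\operatorname{tr}\kappa_J(\exp Y)$ is $|V^\gamma|^{1/2}$ times the average of the conjugates of $\psi\langle X_+,Y\rangle$.

So if the input on $G^0(F)_x$ has density $D$, then in the Frobenius formula we may replace the inducing character by
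$$\varepsilon_x(\gamma)\,|V^\gamma|^{1/2}\,1_{\mathfrak j^0_{x,0}+\mathfrak k}(Y)\int_{\mathfrak j^{0*}}D(\gamma,Z)\,\psi\langle Z,Y\rangle\,dZ.$$

Its Fourier transform spreads $D$ uniformly over the annihilator of $\mathfrak k$ in the complement of $\mathfrak j^{0*}$. By the genericity of $X_+$ and Hensel's lemma, this spreading is achieved by conjugation (cf. [Yu, §8]). Finally,
$$\operatorname{vol}\mathfrak k=|V^\gamma|^{1/2}\,|\mathrm{disc}_{J/J^0}(X_+)|^{-1/2}.$$
So the contribution to the character is
$$\frac{\varepsilon_x(\gamma)\,|\mathrm{disc}_{J/J^0}(X_+)|^{1/2}}{\operatorname{vol}(J^1\cap G^0(F)_x)}\int_{\mathfrak j^{0*}}D(\gamma,Z)\,\hat\mu^J(Z,Y)\,dZ.\tag{5.2}$$

**Step 3: the sign.** Let $T'\subset G^0$ be an elliptic maximal torus whose point in the building is $x$. We claim that
$$\varepsilon_x(\gamma)=\varepsilon_{G/G^0}(\gamma)\qquad\text{for }\gamma\in T'(F).\tag{5.3}$$

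Suppose first that $G^0=T'$, and compare (5.2) with Theorem 2.1(1). Varying the tame part of the character of $T'$ isolates the terms belonging to a given $\gamma\in T'(F)$. The Fourier transforms in these terms have nonzero constant terms of the same sign, so their sum is nonzero. This gives (5.3).

In general, replace $X_+$ by $X_+/\lambda$, where $\lambda$ is a large and divisible power of $p$. This does not change the right side. It does not change $V$ as a symplectic $G^0(F)_x$-module. It does not change the twisting character, by the formula in [FKS, §3]. So it does not change the left side either.

Now add a $G^0$-regular element of $\mathfrak t'^*$ whose root values have absolute value greater than $1$ but smaller than the nonzero root values of $X_+/\lambda$. Apply the first case to $T'\subset G$ and to $T'\subset G^0$, and divide. This proves (5.3).

By Proposition 4.1(a), each $\gamma$ that contributes lies in such a torus. We may take an elliptic maximally unramified torus of $J\cap L_\xi$ with vertex $x$ [K19, §3.4].

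**Step 4: conclusion.** Insert (5.1) and (5.3) into (5.2), and put $J_\xi=J\cap L_\xi$. Each coset $Z+\mathfrak j^{0*}_{x,0+}$ in the support is swept out uniformly by the conjugates of $Z+\mathfrak j^*_{\xi,x,0+}$. So the twisted character at $\gamma\exp Y$ is
$$\sum_{(\xi,x)}\frac{\varepsilon_{G/L}(\gamma)\,|\mathrm{disc}_{J/J_\xi}(\xi)|^{1/2}}{\operatorname{vol}(J^1\cap L_\xi(F)_x)}\int_{\mathfrak j_\xi^*}D_{\xi,x}(\gamma,Z)\,\hat\mu^J(Z,Y)\,dZ,$$
where $(\xi,x)$ runs over the $J^1$-orbits of $\gamma$-fixed pairs.

Apply the Weyl integration formula on $\mathfrak j_\xi^*$. By Proposition 4.1(b) and equivariance, the orbital integrals vanish on every Cartan subalgebra that does not come from $T_s$. On the others, substitute (4.2). The result is the average over $X$ of
$$\sum_j\varepsilon_{G/L}(\gamma)\,\Xi_s^{L_\xi}(j,\gamma,X)\,\hat\beta_{jX}(Y),\qquad \xi=jX^0.$$
By Lemma 3.1 this is $\Theta^s$. ∎

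In particular, on the elliptic set $\Theta^s$ does not depend on $X_c$. So (2.3) gives
$$\Theta^{usu^{-1}}=\omega_u^{-1}\,\Theta^s.\tag{5.4}$$

**Corollary 5.2.** *If Theorem B holds for the inner twists of $L_{\Omega'}$, then it holds for $G$ after restriction to the preimage of $\Omega'$ in $\mathcal S$.*

*Proof.* Apply $\mathrm{Ind}$ to the operators for $L_{\Omega'}$. The twisted character of an induced operator depends only on the twisted character of the original operator. The group $L_s$ is the same for $G$ and for $L_{\Omega'}$. Now use transitivity, together with Proposition 5.1 for both groups. ∎

## 6. Multiplicativity

We prove Theorem B by induction on the semisimple rank. It is trivial for tori. If $L_\Omega\neq G$, it follows from Corollary 5.2. So we may assume that $(G,\varphi)$ is standard.

Let $\mathcal S_0$ be the kernel of $\mathcal S\to\Omega$. For $\pi$ in the packet, put
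$$\mathcal S_\pi=\{s:\pi\otimes\omega_s\cong\pi\}\supset\mathcal S_0.$$
Since $\Pi$ is multiplicity free, Proposition 5.1 gives unique operators $I_s^\pi$ on $\pi$, for $s\in\mathcal S_\pi$, such that $\Theta^s=\sum_\pi\Theta_{I_s^\pi}$.

It suffices to show that each map $s\mapsto I^\pi_s$ is an anti-homomorphism. We can then induce from $\mathcal S_\pi$ to $\mathcal S$, for one $\pi$ in each orbit. By (5.4), the resulting action has the required traces.

By Corollary 5.2 and the induction hypothesis, $I^\pi$ is an anti-homomorphism on the preimage of every proper subgroup of $\Omega$. So only the case $\pi=\pi_r$ remains. We drop the superscript, fix a Coxeter element $s$, and keep the notation of §4.

Every $I_u$ has eigenvalues of absolute value $1$, by (4.6) or by the induction hypothesis. By (5.4),
$$I_{uvu^{-1}}=I_u^{-1}I_vI_u.\tag{6.1}$$
For $t\in\mathcal S_0$, the operator $I_t$ acts on $\Sigma^\circ$ by the scalar $\langle t,\operatorname{inv}(j_X,j_S)\rangle$.

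**Lemma 6.1.** *For $t\in\mathcal S_0$ we have $I_{ts}=I_sI_t$.*

*Proof.* The tori of $s$ and $ts$ differ by a change of uniformizer, and we follow (4.6) through this change.

*Transport of structure.* Choose compatible roots $\varpi^a$, for $a\in\mathbb Z_{(p)}$, fixed by $\sigma$. Put $\mathbf e(a)=\tau(\varpi^a)/\varpi^a$, and extend $\mathbf e$ linearly to cocharacters.

Let $\mathcal M$ be the multiplicative group of the maximal tame extension modulo its principal units. For $\ell\in\mathbb Z$, let $\alpha$ be the automorphism of $\mathcal M$ that fixes the roots of unity and sends
$$\varpi^a\mapsto\varpi^a\,\mathbf e\big(\ell a/(q-1)\big).$$
It preserves the valuation, commutes with $\tau$, and satisfies $\alpha^{-1}\sigma\alpha=\tau^\ell\sigma$.

Tame class field theory depends only on the Galois module $\mathcal M$ and its valuation. The same is therefore true of the correspondence for tame characters of tori, of tame $\chi$-data, and of the resulting $L$-embeddings. So $\alpha$ transports all of these. It carries $\varphi$ to the parameter $\varphi^\alpha$ given by
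$$\varphi^\alpha(\tau)=c,\qquad\varphi^\alpha(\sigma)=c^\ell\varphi(\sigma).$$

The assertion is insensitive to scalars, so we may work with lifts to $\hat G_{sc}$. Write $t=(1-w)t'$ with $t'\in\hat S_{sc}$. The image of $(1-\sigma)t'$ lies in $\hat S_{ad}^w=\langle c\rangle$. So for some $\ell$,
$$(1-\sigma)t'\cdot c^\ell=z^{-1}\quad\text{with }z\in Z(\hat G).$$
Then $\varphi$ is the unramified twist of $t'\varphi^\alpha t'^{-1}$ by $z$, and $ts=t'st'^{-1}$.

Use primes for the objects of §4.2 formed with the uniformizer $\varpi'=\alpha(\varpi)$. Transport by $\alpha$ and $t'$ identifies $T_{ts}$ with $T'$. The Kottwitz signs and root numbers are unchanged, since the inertia actions and the ranks are. Hence
$$\vartheta(j_1',\gamma',\delta P')=z(\beta)\,\vartheta(j_1,\gamma,\delta P).\tag{6.2}$$

*Comparing the two models.* We have $b'=\mathbf e(\ell\nu/(q-1))\,b$ and $\gamma'=\mathbf e(\ell\beta/(q-1))\,\gamma$. Put
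$$g=\mathbf e\Big(\frac{\ell}{q-1}\,(q\sigma-1)^{-1}\nu\Big).$$
This element is scalar on each block, and $g^{-1}b\,\sigma_1(g)=b'$. So $\operatorname{Ad}(g):G'_r\to G_r$ is rational, and it preserves $x$, $N$ and $\mathsf U$.

Using (4.3), we find
$$g\gamma'g^{-1}=y\gamma,\qquad y=\mathbf e\big(\ell\,(q\sigma-1)^{-1}\sigma\beta\big)\in\mathsf C(\mathbb F_q).$$
Tame reciprocity says that $\theta\big(\mathbf e((q\sigma-1)^{-1}v)\big)=c(v)^{-1}$ for $v\in X_*(S)$. So $\theta(y)=c(\sigma\beta)^{-\ell}$.

Now evaluate the equation defining $z$ at $\sigma\beta$. Using $z(\sigma\beta)=z(\beta)$ and (4.3), we get
$$z(\beta)=t'\big((1-\sigma)\beta\big)\,c(\sigma\beta)^{-\ell}=t(\nu)\,\theta(y).\tag{6.3}$$

*The pairings.* Put $j'=\operatorname{Ad}(g)j_1'$. Both $P$ and $P'$ are Hessenberg, so the base points for $T$ and $T'$ are the inclusions. Apply the product rule to $(ts,s^{-1},t^{-1})$ and the embeddings $(j',j_1,j_S)$.

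The cocycle is given by a triple $(b'',b,b_S)$ in the fibre product of $T'$, $T$ and $S$ over $G/G_{der}$. Let $\nu_0$ be the central projection of $\nu$. Removing the central part of $g$ gives
$$b''=b'\,\mathbf e\big(-\ell\nu_0/(q-1)\big).$$
Under the $\breve F$-isomorphism $T'\cong T$ dual to $\operatorname{Ad}(t')$, the element $b'$ corresponds to $b\,\mathbf e(\ell\nu_0/(q-1))$. So $b''$ corresponds to $b$, and the first two entries together contribute $1$.

The torus $j_SS$ and the base point for $S$ are both conjugate to the diagonal torus by elements of $SL_n(\mathcal O_{\breve F})$. For $j_SS$ the element can be taken block diagonal. So $b_S$ is $\nu(\varpi)$ times a unit, and the third entry contributes $t(\nu)^{-1}$.

Combining this with (6.2) and (6.3) gives
$$\Xi_{ts}(j',y\gamma,\delta P')=\Xi_s(j_1,\gamma,\delta P)\,\langle t,\operatorname{inv}(j_X,j_S)\rangle\,\theta(y).$$

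By (4.6), the operator $I_{ts}$ on $W$ is the left side times $\gamma^{-1}y^{-1}$. On the line $W\cap\Sigma^\circ$, the element $y$ acts by $\theta(y)$. So $I_{ts}=I_sI_t$ on that line. The two operators are proportional, and hence equal. ∎

The second relation uses the following matrix computation.

**Lemma 6.2.** *Let $X_1,\dots,X_l$ be $h\times h$ matrices in $\mathrm{Kos}$, over a field, with pairwise coprime characteristic polynomials $Q_a$. For an ordering $o$ of the indices, let $X_o$ be their block sum. Then there are $g_o\in SL_{lh}$ with $g_oX_og_o^{-1}\in\mathrm{Kos}$, with the following properties.*

1. *The construction is compatible with field automorphisms and with $(X,g)\mapsto(X^\dagger,(g^\dagger)^{-1})$.*
2. *The matrix $g_o^{-1}g_{o'}$ is a block permutation times a block diagonal matrix. Each pair $\{a,a'\}$ ordered differently by $o$ and $o'$ contributes $Q_{a'}(X_a)^{\pm1}$ to block $a$ and $Q_a(X_{a'})^{\mp1}$ to block $a'$.*

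*Proof.* Fill the subdiagonal of $X_o$ with ones, to get a Hessenberg matrix $X^+$. It is conjugate to $X_o$ by a unique block lower unipotent matrix, and to a point of $\mathrm{Kos}$ by a unique upper unipotent matrix. Let $g_o$ be the product. Uniqueness gives (1).

Let $u_a$ be the first basis vector of block $a$. Then $Q_a(X^+)$ carries $u_a$ to the first basis vector of the next block. It follows that
$$g_o^{-1}v_1=\sum_a\ \prod_{a'\text{ before }a}Q_{a'}(X_a)^{-1}\,u_a.$$
This vector is cyclic for $X_o$, so it determines $g_o$. Comparing the vectors for $o$ and $o'$ gives (2). ∎

**Lemma 6.3.** *For all $k\ge1$ we have $I_{s^k}=I_s^k$.*

*Proof.* First, $\vartheta(j_1,\cdot,\delta P)$ is multiplicative on the topologically semisimple elements of $T(F)$. To see this, apply (5.3) with $G^0=T$ and $X_+=\delta P/\lambda$. The filtration at the barycentre jumps only at $\frac1n\mathbb Z$, and half the depth does not lie in that set. So $V=0$, and $\varepsilon_x$ is a character.

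By (4.6), $I_s^k\gamma^k$ therefore acts on $W$ by $\Xi_{s^k}(j_1,\gamma^k,\delta P)$, computed with the torus $T$. The operators $I_s^k$ and $I_{s^k}$ differ by a scalar of absolute value $1$. So it suffices to show that $\operatorname{tr}(I_{s^k}\gamma^k\mid W)$ is a nonnegative multiple of this number.

*Notation.* Let $J$ now be the centralizer of $\gamma^k$. Put
$$l=\gcd(k,n),\qquad n'=\gcd(kr',n),\qquad h=n'/l,\qquad\varpi_1=P^{n'},\qquad \breve F_1=\breve F[\varpi_1].$$
Then $J_{\breve F}=GL_{n'}(\breve F_1)\times GL_1$. The dual group $\hat J$ contains $\hat H=Z_{\hat G}(s^k)$, and $\hat H$ contains both $\hat T$ and $\hat T_2:=\hat T_{s^k}$.

*Reduction to an identity of pairings.* By (4.4) and (5.1), the trace is a positive combination of terms $\varepsilon_{G/L}(\gamma^k)\,D_{\xi,x}(\gamma^k,Z)$, with $L=L_{s^k}$ and $Z\in\delta\,\mathrm{Kos}(\mathsf j)$. Fix a nonzero term.

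The group $L_\xi$ is the stabilizer of a decomposition $\breve F^n=\bigoplus_{a=1}^lV_a$ into summands of equal dimension. Each $V_a$ is an $\breve F_1$-space of dimension $h$. By Proposition 4.1(a), $x$ is a vertex for each $GL(V_a/\breve F_1)$. So $h\mid m$, and $Z/\delta$ has one Jordan block on each $V_a$, with distinct eigenvalues $c_a$.

Regard $\gamma^k$ also as an element of $Z(J)\subset T_2$. Its image under any embedding $T_2\to L_\xi$ has the same irreducible minimal polynomial on each $V_a$ as $\gamma^k$. So the two are stably conjugate in $L_\xi$.

Fix a regular $X\in X^0+\mathfrak t^*_{2,0+}$ lying in $\mathfrak{sl}_n$. Since $Z$ is regular, it lifts to a rational element of $\operatorname{Lie}(J\cap L_\xi)$ with the same invariants as $X$. This gives an embedding $j_2:T_2\to J\cap L_\xi$ that is the identity on $Z(J)$, with $j_2X$ reducing to $Z$.

By Proposition 4.1(c) and Lemma 3.1, our term is a positive multiple of $\Xi_{s^k}(j_2,\gamma^k,X)$. By (3.2), it remains to prove
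$$\langle s^k,\operatorname{inv}(j_X^J,j_2)\rangle_J=\langle s^k,\operatorname{inv}(j^J_{\delta P},j_1)\rangle_J.\tag{6.4}$$

Use conjugators in $SL_{n'}(\breve F_1)$. The two invariants are then represented by some $m_2\in T_2(\breve F)$ and by $b\in T(\breve F)$.

Both tori map to the torus dual to $Z(\hat H)$. On the $GL_n$-components, denote this map by $\det_H$. It takes values in $\breve E^\times$, where $\breve E=\breve F[P^l]$ has degree $h$ over $\breve F_1$. On $T$ it is the norm. On an element of $T_2$ that is scalar on each $V_a$, it is the product of the scalars.

Since $s^k$ is central in $\hat H$, the product rule shows that the quotient of the two sides of (6.4) depends only on the Kottwitz invariant of $\det_H(m_2)/\det_H(b)$. This element has norm one over $\breve F_1$, and its Kottwitz invariant is its reduction, which lies in $\mu_h$. We have
$$\det\nolimits_H(b)=(-1)^{(l-1)r}\,\varpi_1^{r/h}.$$

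*Computing $m_2$.* Let $X_a\in\mathrm{Kos}$ have the characteristic polynomial of $j_2X/\delta$ on $V_a$. Consider a matrix that conjugates one $X_o$ to another and whose blocks are scalars times topologically unipotent elements. Call the product of the scalars its *weight*. It is defined modulo principal units, and weights multiply.

The matrix $Q_{a'}(X_a)$ is $(c_a-c_{a'})^h$ times a topologically unipotent element. So the matrices $g_o^{-1}g_{o'}$ of Lemma 6.2 have weight $(\pm1)^h$.

Order the $V_a$ according to the blocks of $\mathsf J$ that contain them. The base point in $J^*$ sends $X$ to $g_o\,\delta X_o\,g_o^{-1}$. Frobenius only reorders the blocks, so $g_o^{-1}\sigma_1(g_o)$ has weight $(\pm1)^h$.

Next apply Lemma 6.2 over the residue field, in each factor $GL_m$ of $\mathsf J$. Since $Z\in\delta\,\mathrm{Kos}$, this gives $\bar g\in\prod SL_m$ carrying $\delta\bar X_o$ to $Z$. Lift it to $g\in SL_{n'}(\breve F_1)$ with $g\,\delta X_o\,g^{-1}=j_2X$. This is possible by Hensel's lemma, since the $c_a$ are distinct and the blocks are regular.

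The Frobenius $\operatorname{Ad}(b)\sigma_1$ preserves the pinning of $\mathsf J$ and fixes $Z$. So $g^{-1}b\,\sigma_1(g)\,b^{-1}$ also has weight $(\pm1)^h$. Finally, since $h\mid r$, the matrix $b$ permutes the blocks and has weight $\varpi_1^{r/h}$.

We have $m_2=\big(g^{-1}b\,\sigma_1(g)\big)\big(g_o^{-1}\sigma_1(g_o)\big)^{-1}$. Therefore
$$\frac{\det_H(m_2)}{\det_H(b)}\equiv(\pm1)^h\,(-1)^{(l-1)r}.$$
If $h$ is even, then so is $r$, and this equals $1$. If $h$ is odd, it is an element of $\mu_h\cap\{\pm1\}$, so it again equals $1$. This proves (6.4). ∎

*End of the proof of Theorem B.* Every element of $\mathcal S$ has the form $ts^k$ with $t\in\mathcal S_0$ and $k\ge1$. We have $I_{ts^k}=I_{s^k}I_t$: if $s^k$ is Coxeter this is Lemma 6.1, and otherwise it is the induction hypothesis. Lemma 6.3 then gives $I_{ts^k}=I_s^kI_t$.

Using (6.1), for $t_1,t_2\in\mathcal S_0$ we get
$$I_{t_1s^k\,t_2s^{k'}}=I_s^{k+k'}\,I_{s^kt_2s^{-k}}\,I_{t_1}=I_s^{k'}I_{t_2}\,I_s^kI_{t_1}=I_{t_2s^{k'}}\,I_{t_1s^k}.$$
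This proves Theorem B, and with it Theorem A. ∎
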